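# Differentially Private Assignments Attaining the SDP Ratio of Every Max-CSP

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider maximum constraint satisfaction problems (Max-CSPs) in which each constraint is the private data of one individual. Without privacy, the basic semidefinite program (SDP) gives every Max-CSP $\Lambda$ an approximation ratio $\alpha_\Lambda$ that is optimal under the Unique Games Conjecture. We show that this ratio can be attained privately. For every $\Lambda$ and every $\gamma>0$, we give a polynomial-time $\varepsilon$-differentially private algorithm that, on $n$ variables, outputs an assignment of expected value at least $(\alpha_\Lambda-\gamma)\,\mathrm{opt}-O(n\log n/\varepsilon)$. Under $(\varepsilon,\delta)$-privacy, $\log n$ can be replaced by $\log(1/\delta)$. Guarantees of this form were previously known for problems that reduce to cuts in graphs, whereas ours holds for every constant arity and alphabet size. We also show that additive error $\Omega(n/\varepsilon)$ is necessary for any ratio better than that of an algorithm which ignores its input.

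## 1 Introduction

Constraint satisfaction instances are often assembled from personal data.

- **Public decisions.** A participant asks that at least one of three options be adopted.
- **Scheduling.** A student reports that several exams must not share a slot.
- **Labeling.** A confidential record says that a few items should receive compatible labels.

In each case the assignment is published, while the constraints should stay hidden. Differential privacy (DP) [DMNS06] formalizes this requirement.

Each half of the problem is well understood separately. If running time is ignored, the exponential mechanism [MT07] finds a private assignment within $O(n/\varepsilon)$ of the optimum. If privacy is ignored, a single SDP gives the best polynomial-time ratio for every Max-CSP, assuming the Unique Games Conjecture (UGC) [Rag08, RS09].

For problems on graphs, the two can be combined by releasing a private synthetic graph and running a non-private algorithm on it. We know of no efficient release with comparable error for constraints on three or more variables. This leaves the following question.

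*Can a private polynomial-time algorithm attain the optimal non-private ratio of every Max-CSP, with additive error close to that of the exponential mechanism?*

We answer it affirmatively, losing one logarithmic factor in the additive error.

### 1.1 Basic Definitions and Our Contributions

**Definition 1 (Max-CSP).** A Max-CSP $\Lambda$ is a finite family of payoffs $P:[q]^{k'}\to[0,1]$, none identically zero, with $q\ge2$ and arities $1\le k'\le k$. A *constraint* $c$ applies a payoff to a tuple of distinct variables from $[n]$. We write $P_c(x)$ for its value at $x\in[q]^n$. An *instance* $I$ is a multiset of constraints. We set $\mathrm{val}_I(x)=\sum_{c\in I}P_c(x)$ and $\mathrm{opt}(I)=\max_x\mathrm{val}_I(x)$.

**Definition 2 (Differential privacy [DMNS06]).** Two instances on $[n]$ are *neighbors* if one is obtained from the other by adding a constraint. An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-DP if
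$$\Pr[\mathcal A(I)\in O]\le e^\varepsilon\Pr[\mathcal A(I')\in O]+\delta$$
for all neighbors $I,I'$ and all sets $O$. The case $\delta=0$ is called *pure*.

Let $\mathrm{sdp}(I)$ be the value of the basic SDP, recalled in Section 2.2, and let
$$\alpha_\Lambda=\inf_I \frac{\mathrm{opt}(I)}{\mathrm{sdp}(I)}.$$

**Theorem 3.** Fix $\Lambda$ and $\gamma>0$. For all $n\ge2$, $\varepsilon\in(0,1]$ and $\delta\in[0,1/2]$, there is an $(\varepsilon,\delta)$-DP algorithm, running in time polynomial in $n$ and $|I|$, whose output $x$ satisfies
$$\mathbb E\,\mathrm{val}_I(x)\ \ge\ (\alpha_\Lambda-\gamma)\,\mathrm{opt}(I)-O_{\Lambda,\gamma}\!\left(\frac{n\log\min\{n,1/\delta\}}{\varepsilon}\right).$$
For $\delta=0$ the additive error is $O_{\Lambda,\gamma}(n\log n/\varepsilon)$.

Known bounds on $\alpha_\Lambda$ now transfer to the private setting, up to $\gamma$:

| Constraints | Uniformly random assignment | Theorem 3 |
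|---|---|---|
| Clauses of length at most 3 | $1/2$ | $7/8$ [KZ97, Zwi02] |
| Boolean predicates on 3 variables | $1/8$ | $1/2$ [Zwi98] |
| Boolean predicates on $k$ variables | $2^{-k}$ | $\Omega(k/2^k)$ [CMM09] |

Theorem 15 gives a finer statement that also covers guarantees for nearly satisfiable instances.

Under the UGC, achieving ratio $\alpha_\Lambda+\gamma$ is NP-hard for every $\gamma>0$ [Rag08]. An additive error polynomial in $n$ does not help, since repeating all constraints makes it negligible. So the ratio in Theorem 3 is optimal under the UGC unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

We next turn to the additive error. For a distribution $\omega$ on $[q]$, let $P(\omega)$ be the mean of $P$ on independent samples from $\omega$. Define
$$\rho_\Lambda=\min_{\theta}\max_{\omega}\frac{\mathbb E_{P\sim\theta}P(\omega)}{\mathbb E_{P\sim\theta}\max P},$$
where $\theta$ ranges over distributions on $\Lambda$. By the minimax theorem, ratio $\rho_\Lambda$ can be achieved without reading the input: draw $\omega$ from a suitable distribution, then draw every variable from $\omega$.

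**Theorem 4.** For every $\Lambda$ and $\eta>0$ there is $c_0>0$ with the following property. Let $n\ge1/c_0$ and $\delta\le\varepsilon\le c_0$. If an $(\varepsilon,\delta)$-DP algorithm has expected value at least $(\rho_\Lambda+\eta)\,\mathrm{opt}(I)-A$ on every $n$-variable instance, then $A\ge c_0n/\varepsilon$.

Thus, if $\alpha_\Lambda=\rho_\Lambda$, privacy costs nothing. Otherwise, for small $\varepsilon$, the additive error needed to approach $\alpha_\Lambda$ in polynomial time lies between $\Omega(n/\varepsilon)$ and $O(n\log n/\varepsilon)$.

We do not close this logarithmic gap. Our constants are also large: the one in the error is exponential in $\mathrm{poly}(kq/\gamma)$, and the one in the running time is doubly exponential, as in [RS09].

### 1.2 Related Work

Gupta, Ligett, McSherry, Roth and Talwar [GLM+10] began the systematic study of private combinatorial optimization. The closest algorithmic results come from cut release.

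Eliáš, Kapralov, Kulkarni and Lee [EKKL20] release all cuts of an $m$-edge graph with error $\tilde O(\sqrt{mn/\varepsilon})$ under approximate DP. Since $\sqrt{mn/\varepsilon}\le\gamma m+n/(\gamma\varepsilon)$, this gives a guarantee like Theorem 3 for Max-Cut, with more logarithmic factors. The same reasoning extends to arity two.

Later work allowed multiplicative error in the release [ACD+25, FLP+26]. Eliáš et al. [EKK+26] reached nearly linear additive error in polynomial time and applied it to Max-Cut, Max-$k$-Cut and correlation clustering; see also Liu and Meng [LM26]. For cut problems, these methods can have a much better dependence on $\gamma$ than ours.

At higher arity, the direct form of release perturbs the multiplicity of every possible constraint. This changes the values of assignments by about $n^{(k+1)/2}/\varepsilon$. To our knowledge, Theorem 3 is new for general CSPs of arity at least three, even when $\delta>0$.

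Dharangutte, Liu, Manurangsi, Rafiey, Vajanopath and Zou [DLM+26] study private Max-CSP with no additive error. For small $\varepsilon$, they show that the advantage over a random assignment is $O(\varepsilon)$. They match this bound on restricted classes, such as bounded-degree triangle-free instances. Our results are complementary: they show that the full non-private ratio returns once there are $C\log n/\varepsilon$ constraints per variable. Theorem 4 is a group-privacy argument in the same spirit as the lower bounds of [DLM+26, DMN23].

### 1.3 Our Techniques

**The log-determinant sketch.** We start from the mechanism behind Peng and Xu's release of triangle-motif cuts [PX25], which goes back to [EKKL20] and builds on [BBDS12]. One adds $\lambda\log\det X$ to an SDP objective and publishes only a Gaussian vector with covariance $X$. The regularizer costs roughly $\lambda n$, and it makes the law of this vector insensitive to a single record.

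Peng and Xu showed that the mechanism can serve a nonlinear problem, once that problem is given a convex formulation. In both papers the Gaussian vector is a noisy gradient used to fit a synthetic graph.

**Our approach for Max-CSP.** We apply the mechanism to the basic SDP itself and round the Gaussian vectors directly. There are three steps.

First, we eliminate the local distributions of the SDP. Each constraint then contributes a concave function of a constant-size submatrix of $X$. The only object that must be made private is a matrix of order $O(n)$, whatever the arity.

Second, we sample the dual of the regularized SDP instead of solving it. At the exact optimum, one new constraint can move every Lagrange multiplier, which obstructs pure privacy. For a Gibbs sample, we can compare neighboring instances by shifting only a few diagonal multipliers. The shift increases the dual matrix, so the determinant changes in the favorable direction. This gives a large but constant privacy parameter, which subsampling reduces to $\varepsilon$.

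Third, we use the variable folding of Raghavendra and Steurer [RS09]. It needs only a constant number of random projections of the SDP solution, and our sketches supply them.

Several ingredients have precedents. Log-concave sampling is used for pure privacy in [HT10, BST14, HKM22]. Absorbing an edge by shifting per-vertex variables appears in private cut algorithms [DMN23, CDFZ24].

**Key differences from the earlier use of the sketch.**

- The objective is nonlinear in $X$, and every constraint has its own multipliers.
- The multipliers are random and are never released.
- There is no synthetic instance and no mirror descent.
- The sketch is a mixture of Gaussians. We prove that its *mean* covariance is nearly optimal, which is enough for folding.

## 2 Preliminaries

We write $A\bullet A'=\mathrm{tr}(A^\top A')$, and $\|A\|_1$ for the sum of the absolute values of the entries of $A$. Running times count real arithmetic operations and draws of uniform or Gaussian variables.

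### 2.1 Differential Privacy

**Lemma 5 (Exponential mechanism [MT07]).** Let $\mathcal R\subseteq[q]^n$ be fixed. Sampling $x\in\mathcal R$ with probability proportional to $e^{\mathrm{val}_J(x)}$ is $(1,0)$-DP, and
$$\mathbb E\,\mathrm{val}_J(x)\ge\max_{\mathcal R}\mathrm{val}_J-\ln|\mathcal R|.$$

*Proof.* Adding a constraint multiplies each weight, and hence their sum, by a factor in $[1,e]$. The expected value equals the logarithm of the sum of the weights minus the entropy of $x$. ∎

**Lemma 6 (Subsampling; cf. [KLN+11]).** Let $\mathcal B$ be $(\varepsilon_0,\delta_0)$-DP with $\varepsilon_0\ge1$. Let $\varepsilon\le1$ and $p=\varepsilon e^{-\varepsilon_0}$. Keeping each constraint independently with probability $p$ and then running $\mathcal B$ is $(\varepsilon,p\delta_0)$-DP.

*Proof.* Let $w$ and $w'$ be the probabilities of an event on $I$ and on $I+c$. Conditioning on whether $c$ is kept gives
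$$(1-p)w\le w'\le(1-p)w+p(e^{\varepsilon_0}w+\delta_0).$$
Both $1/(1-p)$ and $1+pe^{\varepsilon_0}$ are at most $e^\varepsilon$. ∎

### 2.2 Moment Matrices and the Basic SDP

Fix real functions $\chi_0=1,\chi_1,\dots,\chi_{q-1}$ on $[q]$ that are orthonormal under the uniform distribution. They satisfy $\chi_j^2\le q$.

Let $\mathcal N=\{0\}\cup([n]\times[q-1])$ and $N=|\mathcal N|$. Encode an assignment $x$ by the vector $\phi(x)\in\mathbb R^{\mathcal N}$ with $\phi_0=1$ and $\phi_{u,j}=\chi_j(x_u)$.

For a constraint $c$, let $\mathcal N_c$ consist of $0$ and the indices belonging to its variables. Then $|\mathcal N_c|\le s:=kq$. We write $X_c$ and $z_c$ for the restrictions of a matrix or vector to $\mathcal N_c$. For a single variable $u$, we define $\mathcal N_u$ and $X_u$ in the same way.

For a signed measure $\mu$ on assignments to a set of variables, let $\mathrm{mom}(\mu)=\int\phi\phi^\top d\mu$, restricted to the corresponding indices. The uniform distribution has the identity $\mathbf I$ as its moment matrix. The basic SDP is
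$$\mathrm{sdp}(I)=\max\Big\{\sum_{c\in I}\mathbb E_{\mu_c}P_c\ :\ X\succeq0,\ \ X_c=\mathrm{mom}(\mu_c)\text{ for all }c\in I\Big\},$$
where $\mu_c$ is a probability distribution on assignments to the variables of $c$. This is the relaxation of [Rag08, RS09], written in the basis $\chi_j$ instead of the indicator basis.

### 2.3 Log-Concave Sampling

**Theorem 7 (Lovász and Vempala [LV06]).** Let $V:\mathbb R^d\to\mathbb R\cup\{+\infty\}$ be convex and given by an evaluation oracle, and let $\pi\propto e^{-V}$ be a probability distribution. Suppose we are given $y_0$ and $T\ge1$ such that

1. $V\le\inf V+T$ on the ball of radius $1/T$ around $y_0$, and
2. $\mathbb E_\pi\|y-y_0\|^2\le T$.

Then one can sample within total variation distance $\xi$ of $\pi$ in time $\mathrm{poly}(d,T,\log(1/\xi))$.

This is the form taken by their bound for hit-and-run when the walk starts from the uniform distribution on that ball.

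## 3 The Algorithm

**Parameters.** Assume $\gamma\le1/2$, and set
$$R=\frac{3k^2q}{\gamma},\qquad \beta=\frac{s^2}{\gamma},\qquad B=\Big\lceil\frac{24Rs^2q^2}{\gamma}\Big\rceil,\qquad r=B^2,$$
$$\varepsilon_1=2\beta(1+2Rs^2q)+6Rs^2q,\qquad \varepsilon_0=r\varepsilon_1+3.$$
These depend only on $k$, $q$ and $\gamma$. The algorithm has two modes.

- If $\delta<1/n$, it runs in *pure mode*, with $\lambda=\lceil\ln(rN/\gamma)\rceil$.
- Otherwise it runs in *approximate mode*, with $\lambda=\lceil\ln(rs/\delta)\rceil$.

In both cases $\lambda=O(\log\min\{n,1/\delta\})$.

**An optimization problem.** Let $\mathcal Y_c$ be the set of symmetric matrices supported on $\mathcal N_c\times\mathcal N_c$ with entries in $[-R,R]$. Define
$$g_c(Y)=\max_x\{P_c(x)+\phi(x)^\top Y\phi(x)\},\qquad f_c(X)=\min_{Y\in\mathcal Y_c}\{g_c(Y)-Y\bullet X\}.$$
The minimax theorem gives
$$f_c(X)=\max_\mu\big\{\mathbb E_\mu P_c-R\,\|X_c-\mathrm{mom}(\mu)\|_1\big\},\tag{1}$$
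where $\mu$ ranges over probability distributions. Hence $f_c\le1$, and $f_c$ is $R$-Lipschitz in $X_c$ for $\|\cdot\|_1$.

For an instance $J$, the regularized SDP is
$$\max\Big\{\sum_{c\in J}f_c(X)+\lambda\log\det X\ :\ X\succ0,\ X_{ii}\le q\Big\}.$$
Its dual has a variable $Y_c\in\mathcal Y_c$ for each constraint, counting repeated constraints separately, and a variable $D_i\ge0$ for each $i\in\mathcal N$. Put
$$M=\mathrm{Diag}(D)+\sum_{c\in J}Y_c,\qquad U=q\sum_iD_i+\sum_{c\in J}g_c(Y_c).$$
The dual minimizes $U-\lambda\log\det M$, and the associated primal point is $X=\lambda M^{-1}$. We use its Gibbs distribution
$$\pi_J(Y,D)\ \propto\ e^{-\beta U}\det(M)^{\beta\lambda}\,\mathbf 1[M\succ0].\tag{2}$$
It is log-concave, because $U$ is convex and $M$ is linear in $(Y,D)$.

A *sketch* of $J$ is obtained by drawing $(Y,D)\sim\pi_J$ and then $z\sim N(0,\lambda M^{-1})$. A coordinate *overflows* if $z_i^2>6q\lambda$.

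**Our algorithm.** Let $\mathrm{rd}(t)$ clip $t$ to $[-B,B]$ and then round it toward zero to a multiple of $1/B$.

> **Algorithm 1** (input: an instance $J$)
>
> 1. With probability $\gamma$, return a uniformly random assignment.
> 2. Draw independent sketches $z^1,\dots,z^r$ of $J$, with fresh $(Y,D)$ for each.
> 3. In pure mode only: if any coordinate overflows, return a uniformly random assignment.
> 4. Give each variable $u$ an independent uniform tag in $[\lceil k^2/\gamma\rceil]$. The *type* of $u$ consists of its tag and the numbers $\mathrm{rd}(z^t_{u,j})$ for $t\le r$ and $j\le q-1$.
> 5. Among the assignments that are constant on each type, return $x$ with probability proportional to $e^{\mathrm{val}_J(x)}$.

> **Algorithm 2** (input: an instance $I$)
>
> 1. Form $J$ by keeping each constraint of $I$ independently with probability $p=\varepsilon e^{-\varepsilon_0}$.
> 2. Run Algorithm 1 on $J$. Sample $\pi_J$ using Theorem 7, with $\xi=\gamma q^{-n}/(2r)$.

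The number of types is at most the constant $K=\lceil k^2/\gamma\rceil(2B^2+1)^{r(q-1)}$.

## 4 Analysis of the Algorithm

Section 4.1 relates the functions $f_c$ to the basic SDP, and Section 4.2 studies the sketch. Sections 4.3, 4.4 and 4.5 treat privacy, utility and running time. Unless stated otherwise, Algorithm 1 samples $\pi_J$ exactly.

### 4.1 The SDP Approximation

A nearly feasible solution can be made feasible at little cost. A lemma of this kind is proved in [RS09]; we include a proof in our coordinates.

**Lemma 8.** Let $J$ be an instance and $X\succeq0$. Suppose each $c\in J$ has a distribution $\mu_c$ with $\|X_c-\mathrm{mom}(\mu_c)\|_1\le1/R$. Then
$$\mathrm{sdp}(J)\ge(1-\gamma)\sum_{c\in J}\mathbb E_{\mu_c}P_c.$$

*Proof.* Let $\eta=1/R=\gamma/(3k^2q)$, and ignore variables that occur in no constraint. For each variable $u$, choose a constraint containing it, and let $\mu_u$ be the marginal on $u$ of that constraint's distribution. Then $\Delta_u=\mathrm{mom}(\mu_u)-X_u$ satisfies $\|\Delta_u\|_1\le\eta$.

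Define a symmetric matrix $Z$ as follows. On $\mathcal N_u$, set
$$Z_u=\gamma\mathbf I+(1-\gamma)\Delta_u\succeq0.$$
These blocks agree at the entry $(0,0)$, and $Z_{00}\ge\gamma/2$. For indices $i,i'$ belonging to different variables, set $Z_{ii'}=Z_{i0}Z_{0i'}/Z_{00}$.

The Schur complement of $Z_{00}$ in $Z$ is block diagonal, and its blocks are the Schur complements of $Z_{00}$ in the matrices $Z_u$. Hence $Z\succeq0$, and so $X'=(1-\gamma)X+Z\succeq0$.

Fix $c$ and let
$$\Delta_c=X'_c-(1-\gamma)\mathrm{mom}(\mu_c)-\gamma\mathbf I=(1-\gamma)\big(X_c-\mathrm{mom}(\mu_c)\big)+(Z_c-\gamma\mathbf I).$$
Then
$$\|\Delta_c\|_1\le\eta+k\eta+2(k\eta)^2/\gamma\le3k\eta.$$
On $\mathcal N_u$, the matrix $\Delta_c$ is the moment matrix of the signed measure $(1-\gamma)(\mu_u-\mu_c|_u)$, which has total mass zero.

With $u,v$ ranging over the variables of $c$, define
$$h(x)=\sum_{u,j}(\Delta_c)_{0,(u,j)}\,\chi_j(x_u)+\sum_{u<v}\sum_{j,j'}(\Delta_c)_{(u,j),(v,j')}\,\chi_j(x_u)\chi_{j'}(x_v).$$
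Let $\nu$ be the uniform distribution on these variables. By orthonormality, $\mathrm{mom}(h\nu)$ agrees with $\Delta_c$ in row $0$ and between different variables. It also agrees on each $\mathcal N_u$, because a signed measure on $[q]$ is determined by the integrals of $\chi_0,\dots,\chi_{q-1}$. Thus $\mathrm{mom}(h\nu)=\Delta_c$.

Finally, $|h|\le q\|\Delta_c\|_1\le\gamma$. Therefore $\mu'_c=(1-\gamma)\mu_c+(\gamma+h)\nu$ is a probability distribution with $\mathrm{mom}(\mu'_c)=X'_c$. Since payoffs are nonnegative, the lemma follows. ∎

### 4.2 Moments of the Sketch

Throughout this subsection, $(Y,D)\sim\pi_J$, $X=\lambda M^{-1}$ and $z\sim N(0,X)$.

**Lemma 9.** For every $i\in\mathcal N$, we have $\mathbb Ez_i^4\le16q^2$ and $\Pr[z_i^2>6q\lambda]\le e^{-\lambda}$.

*Proof.* Condition on all dual variables except $D_i$. Let $\sigma=1/(M^{-1})_{ii}$ be the Schur complement at $i$. It equals $D_i$ minus a constant, and $\det M$ is proportional to it. By (2), $\sigma$ has density proportional to
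$$\sigma^{\beta\lambda}e^{-\beta q\sigma}$$
on a half-line $(\sigma_0,\infty)$ with $\sigma_0\ge0$.

Negative moments of this law are largest when $\sigma_0=0$, where it is a Gamma distribution. So for every positive integer $t\le\beta\lambda/2$,
$$\mathbb EX_{ii}^t=\lambda^t\,\mathbb E\sigma^{-t}\le\frac{(\beta q\lambda)^t}{\prod_{j=0}^{t-1}(\beta\lambda-j)}\le(2q)^t.$$
Since $(2t-1)!!\le t^t$, we get $\mathbb Ez_i^{2t}\le(2qt)^t$.

As $\beta\ge4$, both $t=2$ and $t=\lambda$ are allowed. The first gives the fourth moment. The second, with Markov's inequality, bounds the overflow probability by $3^{-\lambda}$. ∎

In particular, $\overline X=\mathbb EX=\mathbb Ezz^\top$ is finite. We now show that it is nearly optimal.

**Lemma 10.** We have $\displaystyle\sum_{c\in J}f_c(\overline X)\ge\mathrm{opt}(J)-\gamma|J|-2\lambda N$.

*Proof.* Write the unnormalized density (2) as $w=e^{-V}$, where $V=\beta U-\beta\lambda\log\det M$ when $M\succ0$. The function $\det(M)\mathbf 1[M\succ0]$ is the product of the positive parts of the eigenvalues of $M$. Hence $w$ is locally Lipschitz. Moreover, $w$ and its gradient decay exponentially as $D$ grows.

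Consider one block $y$ of the variables: either $Y_c$, with domain $\mathcal Y_c$, or $D_i$, with domain $[0,\infty)$. Let $d$ be its dimension, and let $y^0$ be a fixed point of its domain. The field $(y-y^0)w$ has nonnegative outward flux, because the domain is convex. The divergence theorem, followed by integration over the other blocks, gives
$$\mathbb E\,\langle\nabla_yV,\ y-y^0\rangle\le d.\tag{3}$$

Apply (3) to $Y_c$. The derivative of $\lambda\log\det M$ in a direction $H$ is $H\bullet X$. By convexity,
$$\langle\nabla g_c(Y_c),Y_c-Y^0\rangle\ge g_c(Y_c)-g_c(Y^0)$$
almost everywhere. Therefore
$$\mathbb E[g_c(Y_c)-Y_c\bullet X]\le g_c(Y^0)-Y^0\bullet\overline X+s^2/\beta.$$
Minimizing over the fixed matrix $Y^0\in\mathcal Y_c$ turns the right side into $f_c(\overline X)+\gamma$.

Applying (3) to $D_i$ with $y^0=0$ gives $\mathbb E[qD_i-D_iX_{ii}]\le1/\beta$. Summing over all blocks,
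$$\mathbb E[U-M\bullet X]\le\sum_cf_c(\overline X)+\gamma|J|+N/\beta.$$

Now $M\bullet X=\lambda N$ identically. Also $U\ge\mathrm{opt}(J)$ on the support of $\pi_J$, since every assignment $x$ satisfies
$$\mathrm{val}_J(x)\le\mathrm{val}_J(x)+\phi(x)^\top M\phi(x)\le U.$$
The last step uses $D\ge0$ and $\phi_i^2\le q$. The lemma follows because $1/\beta\le\lambda$. ∎

### 4.3 Privacy Analysis

The next lemma bounds the privacy loss of a sketch in terms of only the coordinates touched by the differing constraint.

**Lemma 11.** Let $J'=J+c$, and let $p_J$ and $p_{J'}$ be the densities of the two sketches. If no coordinate of $z_c$ overflows, then
$$|\ln p_J(z)-\ln p_{J'}(z)|\le\varepsilon_1.$$

*Proof.* For $h>0$, define
$$\Psi_J(h,z)=\int e^{-\beta U}\det(M)^h\,e^{-z^\top Mz/(2\lambda)}\,\mathbf 1[M\succ0].$$
Here $D$ is integrated against Lebesgue measure on $[0,\infty)^{\mathcal N}$, and each matrix variable against the uniform probability measure on its box. Then
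$$p_J(z)=(2\pi\lambda)^{-N/2}\,\frac{\Psi_J(\beta\lambda+\frac12,\,z)}{\Psi_J(\beta\lambda,\,0)}.\tag{4}$$

Fix $Y_c\in\mathcal Y_c$, and let $\Psi'$ be the integral for $J'$ with this variable held fixed. We have $\|Y_c\|_{\rm op}\le Rs$ and $|g_c(Y_c)|\le1+Rs^2q$. Let $\Pi$ be the coordinate projection onto $\mathcal N_c$.

Consider the translation that adds $Rs$ to $D_i$ for each $i\in\mathcal N_c$. It is injective, preserves measure, and keeps $D$ nonnegative. We use it in both directions.

- From a configuration of $J$ to one of $J'$, it increases $M$ by $Rs\,\Pi+Y_c$.
- From a configuration of $J'$ to one of $J$, it increases $M$ by $Rs\,\Pi-Y_c$.

In both cases the increase lies between $0$ and $2Rs\,\Pi$ in the semidefinite order. So $M$ stays positive definite, and $\det M$ does not decrease. The quantity $z^\top Mz/(2\lambda)$ increases by at most $Rs\|z_c\|^2/\lambda$, and $U$ increases by at most $\kappa=1+2Rs^2q$.

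Consequently, each of $\Psi_J(h,z)$ and $\Psi'$ is at least $\exp(-\beta\kappa-Rs\|z_c\|^2/\lambda)$ times the other. Averaging over $Y_c$ gives
$$|\ln\Psi_J(h,z)-\ln\Psi_{J'}(h,z)|\le\beta\kappa+Rs\|z_c\|^2/\lambda.$$
Apply this to the numerator and the denominator of (4). Since $\|z_c\|^2\le6sq\lambda$, the total is at most $2\beta\kappa+6Rs^2q=\varepsilon_1$. ∎

**Theorem 12 (Privacy guarantee).** Algorithm 2 is $(\varepsilon,0)$-DP in pure mode and $(\varepsilon,\delta)$-DP in approximate mode.

*Proof.* We first analyze Algorithm 1 with exact sampling. Let $J$ and $J'$ be neighbors, in either order, that differ in $c$.

In pure mode, Lemma 9 shows that Step 3 is triggered with probability at most $rNe^{-\lambda}\le\gamma$. Let $w_J(x)$ be the probability of returning $x$ in Step 5. Lemma 11, applied to all $r$ sketches, and Lemma 5 give $w_J(x)\le e^{r\varepsilon_1+1}w_{J'}(x)$. Hence
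$$\Pr_J[x]\le2\gamma q^{-n}+w_J(x)\le e^{r\varepsilon_1+1}\big(\gamma q^{-n}+w_{J'}(x)\big)\le e^{r\varepsilon_1+1}\Pr_{J'}[x].$$

In approximate mode, some coordinate in $\mathcal N_c$ overflows with probability at most $rse^{-\lambda}\le\delta$. Outside this event, the same two lemmas apply. So Algorithm 1 is $(r\varepsilon_1+1,\delta)$-DP.

Approximate sampling changes the probability of each output by at most $r\xi=\gamma q^{-n}/2$. By Step 1, each output has probability at least $\gamma q^{-n}$. So each probability changes by a factor in $[1/2,3/2]$. The implemented version of Algorithm 1 is therefore $(\varepsilon_0,0)$-DP in pure mode and $(\varepsilon_0,3\delta/2)$-DP in approximate mode. Lemma 6 completes the proof. ∎

### 4.4 Utility Analysis

Call a pair $a,b\ge0$ *valid* if every $\Lambda$-instance $J$ satisfies
$$\mathrm{opt}(J)\ge a\,\mathrm{sdp}(J)-b|J|.$$
For example, $(\alpha_\Lambda,0)$ is valid. The algorithm does not depend on the pair.

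Define the positive semidefinite matrix
$$\tilde X=\frac1r\sum_{t=1}^r\mathrm{rd}(z^t)\,\mathrm{rd}(z^t)^\top,$$
where $\mathrm{rd}$ is applied coordinatewise.

**Lemma 13.** For every $c\in J$, we have $\mathbb Ef_c(\tilde X)\ge f_c(\overline X)-\gamma$.

*Proof.* For all real $t$, we have $|\mathrm{rd}(t)|\le|t|$ and $|\mathrm{rd}(t)-t|\le(1+t^2)/B$. By Lemma 9, the $L_2$ norms of $z_i$ and of $\mathrm{rd}(z_i)-z_i$ are at most $2\sqrt q$ and $5q/B$. The Cauchy–Schwarz inequality gives
$$\mathbb E|\mathrm{rd}(z_i)\mathrm{rd}(z_j)-z_iz_j|\le20q^2/B.$$

The product $z_iz_j$ has mean $\overline X_{ij}$ and variance at most $16q^2$. So the average of $r=B^2$ independent copies has expected error at most $4q/B$.

Altogether, $\mathbb E\|\tilde X_c-\overline X_c\|_1\le24s^2q^2/B\le\gamma/R$. Now use the Lipschitz bound from (1). ∎

**Lemma 14.** For every valid pair, the implemented version of Algorithm 1 satisfies
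$$\mathbb E\,\mathrm{val}_J(x)\ge a\,\mathrm{opt}(J)-b|J|-(4a+3)\gamma|J|-2a\lambda N-K\ln q.$$

*Proof.* Step 1, Step 3 and the sampling error each affect the output with probability at most $\gamma$. We ignore all three, at a total cost of $3\gamma|J|$.

Call $c$ *good* if $f_c(\tilde X)>0$ and its variables have distinct tags. The second condition fails with probability at most $\gamma$, and $f_c\le1$. So Lemmas 10 and 13 give
$$\mathbb E\sum_{c\text{ good}}f_c(\tilde X)\ge\mathrm{opt}(J)-3\gamma|J|-2\lambda N.$$

Form an instance $J^*$ whose variables are the types. It contains each good constraint, with every variable replaced by its type. These types are distinct within each constraint, so $J^*$ is a $\Lambda$-instance.

The entries of $\tilde X$ depend on a variable only through its type. Restricting $\tilde X$ to one representative of each type therefore gives a positive semidefinite matrix for $J^*$, in which each good $c$ still has submatrix $\tilde X_c$.

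For a good $c$, let $\mu_c$ attain the maximum in (1). Since $f_c(\tilde X)>0$, we have
$$\|\tilde X_c-\mathrm{mom}(\mu_c)\|_1\le1/R\qquad\text{and}\qquad\mathbb E_{\mu_c}P_c\ge f_c(\tilde X).$$
Lemma 8 then gives
$$\mathbb E\,\mathrm{sdp}(J^*)\ge\mathrm{opt}(J)-4\gamma|J|-2\lambda N.$$

By validity, $\mathrm{opt}(J^*)\ge a\,\mathrm{sdp}(J^*)-b|J|$. An assignment of $J^*$ extends to an assignment of $J$ that is constant on types and has at least the same value. There are at most $q^K$ such assignments, so Step 5 loses at most $K\ln q$ by Lemma 5. ∎

**Theorem 15 (Utility guarantee).** There is a constant $C=C(k,q,\gamma)$ such that, for every valid pair, the output of Algorithm 2 satisfies
$$\mathbb E\,\mathrm{val}_I(x)\ge a\,\mathrm{opt}(I)-b|I|-(1+a)\Big(4\gamma|I|+\frac{C\lambda n}{\varepsilon}\Big).$$

*Proof.* For a fixed assignment $y$, independence of the sampled constraints gives
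$$\mathbb Ee^{\gamma\,\mathrm{val}_J(y)}\le\exp\big(p(e^\gamma-1)\mathrm{val}_I(y)\big)\le\exp\big(\gamma p(1+\gamma)\mathrm{val}_I(y)\big).$$
Summing over all $q^n$ assignments and using Jensen's inequality,
$$\mathbb E\max_y\big[\mathrm{val}_J(y)-p(1+\gamma)\mathrm{val}_I(y)\big]\le\frac{n\ln q}{\gamma}.$$
Since $\mathrm{val}_I\le|I|$, the output $x$ satisfies
$$\mathbb E\,\mathrm{val}_I(x)\ge\frac1p\,\mathbb E\,\mathrm{val}_J(x)-\gamma|I|-\frac{n\ln q}{\gamma p}.$$
Now apply Lemma 14, using $\mathbb E|J|=p|I|$, $\mathbb E\,\mathrm{opt}(J)\ge p\,\mathrm{opt}(I)$, $N\le nq$ and $1/p=e^{\varepsilon_0}/\varepsilon$. ∎

### 4.5 Complexity Analysis

**Lemma 16.** Algorithm 2 runs in time polynomial in $n$ and $|I|$.

*Proof.* Let $m=|J|$. The distribution $\pi_J$ has dimension at most $N+ms^2$, and its potential $V$ can be evaluated in polynomial time. We check the hypotheses of Theorem 7 at the point $y_0$ with $Y=0$ and $D_i=2$ for all $i$.

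The ball of radius $1/(s(m+1))$ around $y_0$ lies in the domain, and $M\succeq\mathbf I$ on it. So $V\le\mathrm{poly}(n,m)$ on this ball.

On the whole support, Hadamard's inequality gives $\ln\det M\le\sum_i\ln(D_i+Rm)$. Using $\lambda\ln y\le y/2+\lambda\ln(2\lambda)$ and $q\ge2$, we obtain
$$V\ge\beta\sum_iD_i-\mathrm{poly}(n,m).$$

These two bounds verify the first hypothesis. They also show that $\sum_iD_i$ has an exponential tail beyond a polynomial threshold. The variables $Y_c$ are bounded, so the second hypothesis holds with $T=\mathrm{poly}(n,m)$.

Since $\log(1/\xi)=O(n)$, sampling takes polynomial time. Step 5 enumerates at most $q^K=O(1)$ assignments. ∎

*Proof of Theorem 3.* Let $\tau>0$ be the smallest mean of a payoff in $\Lambda$ under the uniform distribution. Then $\mathrm{opt}(I)\ge\tau|I|$. We may assume $\gamma\le1$. Run Algorithm 2 with $\gamma\tau/8$ in place of $\gamma$, and apply Theorem 15 with $(a,b)=(\alpha_\Lambda,0)$, noting that $\alpha_\Lambda\le1$. Privacy and running time follow from Theorem 12 and Lemma 16. ∎

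## 5 The Lower Bound

*Proof of Theorem 4.* Let $\theta$ attain the minimum defining $\rho=\rho_\Lambda$, and put $v=\mathbb E_{P\sim\theta}\max P>0$. Choose $\kappa\in(0,1)$, depending only on $\Lambda$ and $\eta$, so small that
$$(\rho+\eta)(1-\kappa)v-e^\kappa(\rho v+2\kappa)\ge\eta v/2.\tag{5}$$
Assume $n\ge k^2/\kappa$ and $\varepsilon\le\kappa$. Set $h=\lfloor\kappa n/k^2\rfloor$ and $t=\lfloor\kappa/\varepsilon\rfloor$.

Draw $c_1,\dots,c_h$ independently. Each has a payoff drawn from $\theta$, applied to a uniformly random tuple of distinct variables. Let $I$ contain $t$ copies of each.

Whatever its payoff, $c_j$ shares a variable with another $c_{j'}$ with probability at most $hk^2/n\le\kappa$. Constraints that share no variable with the others can be maximized simultaneously. Hence
$$\mathbb E\,\mathrm{opt}(I)\ge(1-\kappa)v\,ht.$$

Now remove the $t$ copies of $c_j$ and run the algorithm. Its output $x$ is independent of $c_j$. Let $\omega$ be the empirical distribution of the entries of $x$. Sampling at most $k$ variables with or without replacement differs by at most $k^2/n\le\kappa$ in total variation. So the expected payoff of $c_j$ at $x$ is at most
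$$\max_\omega\mathbb E_{P\sim\theta}P(\omega)+\kappa=\rho v+\kappa.$$

Restore the copies one at a time and apply Definition 2 at each step. Since $t\delta\le t\varepsilon\le\kappa$, the expected payoff of $c_j$ on input $I$ is at most
$$e^{t\varepsilon}(\rho v+\kappa+t\delta)\le e^\kappa(\rho v+2\kappa).$$

Summing over all constraints and using (5), the additive error satisfies
$$A\ge\frac{\eta v}{2}\,ht\ge\frac{\eta v\kappa^2}{8k^2}\cdot\frac n\varepsilon.$$
This proves the theorem for a small enough $c_0$. ∎

## 6 Conclusion

A constant number of sketches from the log-determinant regularized SDP is enough to round any Max-CSP at its SDP ratio. Sampling the dual makes these sketches usable under pure privacy, and the resulting additive error is within a logarithmic factor of optimal.

Three questions remain. The first is whether error $O(n/\varepsilon)$ is possible in polynomial time under pure privacy. Our logarithm comes from requiring that no coordinate of a sketch overflow. The second is whether the dependence of the error on $k$, $q$ and $1/\gamma$ can be made polynomial. The third is whether the method extends to CSPs with global cardinality constraints, whose rounding algorithms use stronger relaxations.
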